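\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BK}{\mathbb K}
\newcommand{\BH}{\mathbb H}
\newcommand{\BI}{\mathbb I}
\newcommand{\BS}{\mathbb S}
\newcommand{\bu}{\mathbf u}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
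\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Global H\"older solutions of the inviscid primitive equations: non--uniqueness up to the Onsager exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Cauchy problem for the three-dimensional inviscid primitive equations with rotation and heat diffusion in a periodic channel. For all smooth compatible data, all $T>0$ and all $\alpha<1/3$ we construct infinitely many weak solutions on $[0,T]$ whose full velocity is $\alpha$-H\"older continuous. If the initial horizontal velocity depends on the height, infinitely many such solutions conserve the physical energy and infinitely many dissipate it. Thus weak--strong uniqueness fails as soon as there is vertical shear. The exponent $1/3$ is sharp for dissipation, and the assumption of shear cannot be removed.
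\end{abstract}

\section{Introduction}
The primitive equations describe large scale flows of the ocean and the atmosphere, in which the vertical momentum balance reduces to the hydrostatic law. Let $\T=\R/\mathbb Z$, $U=\T^2\times(0,1)$ and $Q=(0,T)\times U$. We write $x=(x_h,z)$ for points of $U$ and $\bu=(v,w)\in\R^2\times\R$ for the velocity. Without viscosity, the velocity, the pressure $p$ and the temperature $\theta$ satisfy
\begin{subequations}\label{eq:PE}
\begin{gather}
\partial_t v+\diver(v\otimes\bu)+\Omega v^\perp+\nabla_h p=0,\label{eq:mom}\\
\partial_z p=-\theta,\qquad \diver\bu=0,\label{eq:hyd}\\
\partial_t\theta+\bu\cdot\nabla\theta=\cL\theta,\qquad \cL=\kappa_1\Delta_h+\kappa_2\partial_z^2.\label{eq:temp}
\end{gather}
\end{subequations}
Here $\Omega\in\R$ and $\kappa_1,\kappa_2>0$ are constants, and the divergence of a matrix is taken row by row. The boundary and initial conditions are
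\begin{equation}\label{eq:bc}
w=\theta=0\ \text{ on }(0,T)\times\partial U,\qquad v(0)=v_0,\quad\theta(0)=\theta_0.
\end{equation}
For $\theta=0$ one obtains the hydrostatic Euler equations.

We first review what is known. The viscous system has global regular solutions \cite{CT}. The inviscid one is locally solvable for analytic data \cite{KTVZ}, but it is ill-posed in Sobolev spaces \cite{Ren} and smooth solutions can blow up \cite{CINT}. Chiodaroli and Mich\'alek \cite{CM} used the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS} to obtain infinitely many global weak solutions in bounded domains for continuous initial velocities. These solutions are merely bounded, and their energy jumps upwards at $t=0$. The same paper provides a specially constructed bounded datum with infinitely many solutions for which $\int|\bu|^2$ does not increase. Recently Boutros, Markfelder and Titi \cite{BMT26} proved a global existence theorem in $L^\infty$ for the hydrostatic Euler equations. They also found data with infinitely many bounded solutions satisfying the local inequality for the natural energy $\frac12|v|^2$. Generalised weak solutions were constructed in \cite{BMT24}.

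Less is known about continuous solutions. Hydrostatic Euler flows with $\bu\in C^\alpha$, $\alpha>1/3$, conserve energy \cite{BMT23}, as Euler flows do \cite{CET}. Below $1/3$, non-conservative solutions exist for the Euler equations \cite{Is18,BDSV,GR} and for the Boussinesq equations \cite{MNY}. The planar flows of Giri and Radu \cite{GR} also solve the hydrostatic Euler equations, but they have $w=0$ and do not depend on $z$. Luo and Xin \cite{LX} constructed H\"older solutions of the Prandtl system and of related models with vertical viscosity.

The purpose of this paper is to solve the Cauchy problem for \eqref{eq:PE} globally in the whole range $\alpha<1/3$, and to replace special wild data by \emph{all} smooth compatible data with vertical shear. The second statement has no analogue for the Euler equations. There, admissible solutions exist for all data \cite{DW}, but they coincide with the classical solution as long as it exists.

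The exponent $1/3$ is reached in \cite{Is18,BDSV} by gluing exact solutions, and in \cite{GR} by solving the linearised equations. For \eqref{eq:PE} both auxiliary problems are ill-posed, so we proceed differently. We use the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DaS} in Lagrangian coordinates, chosen so that consecutive coordinate systems share one foliation. Old and new tubes tangent to this foliation can be placed on different leaves, and so never meet. By adding a divergence-free tensor to the stress, we divert the momentum flux across the leaves away from the set where the coordinates are exchanged. This device is the main new ingredient. Control of the energy comes from a second observation: $w$ carries no energy, so the energy stored in the shear can be released from $t=0$ on.

Several other tools are borrowed. The abstract formulation follows \cite{Fe,CM}. Transported phases, estimates of material derivatives and mollification along the flow come from \cite{Is17,BDIS}. Cut-offs adapted to the size of the stress appear in \cite{DaS}, wavy time cut-offs in \cite{BDSV}, second order potentials in \cite{DS,IL}, and a splitting into horizontal and vertical stresses in \cite{BMT24}.

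The results are stated in Section~\ref{sec:main}. Section~\ref{sec:abs} reduces the existence problem to an abstract system, which is solved in Sections~\ref{sec:exist} and~\ref{sec:osc}. Section~\ref{sec:diss} treats the energy, and Section~\ref{sec:app} collects two linear lemmas.

\section{The main results}\label{sec:main}
We write $\av F=\int_0^1F\,dz$, $\widetilde F=F-\av F$ and $\Gamma\theta=-\int_0^z\theta\,dz'$. The norm of $L^2(U)$ is $\|\cdot\|_2$. H\"older spaces on $\overline Q$ refer to the Euclidean distance in $(t,x)$.

\subsection{H\"older continuous solutions}
\begin{dfn}\label{dfn:weak}
A triple $(\bu,p,\theta)$ of continuous functions on $\overline Q$ is a \emph{continuous weak solution} if
\begin{itemize}
\item \eqref{eq:mom} and \eqref{eq:hyd} hold in $\mathcal D'(Q)$ and \eqref{eq:bc} holds pointwise,
\item $\theta\in W^{1,q}(0,T;L^q(U))\cap L^q(0,T;W^{2,q}(U))$ for all $q<\infty$, and \eqref{eq:temp} holds almost everywhere.
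\end{itemize}
\end{dfn}
Since $w$ is continuous and vanishes on $\partial U$, the equations \eqref{eq:mom} and $\diver\bu=0$ may be tested with functions that do not vanish on $\partial U$. In particular, these solutions satisfy the weak formulation of \cite{CM}.

Let $v_0,\theta_0\in C^\infty(\overline U)$ satisfy the necessary condition $\diver_h\av{v_0}=0$. With $\mathcal PF=F-\nabla_h\Delta_h^{-1}\diver_h\av F$, the system takes the form
\begin{equation}\label{eq:formal}
\partial_tv=-\mathcal P\big(\diver(v\otimes\bu)+\Omega v^\perp+\nabla_h\Gamma\theta\big),\qquad
\partial_t\theta=\cL\theta-\bu\cdot\nabla\theta,
\end{equation}
where $w=-\int_0^z\diver_hv\,dz'$. These relations recursively determine formal Taylor series of $v,w,\theta$ at $t=0$, with coefficients in $C^\infty(\overline U)$.

\begin{dfn}
Such data are \emph{compatible} if all Taylor coefficients of $\theta$ vanish on $\partial U$.
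\end{dfn}
This is the usual parabolic compatibility condition. It holds for every $v_0$ if $\theta_0$ vanishes near $\partial U$, in particular if $\theta_0=0$. It also holds if the even extension of $v_0$ and the odd extension of $\theta_0$ are smooth and $2$-periodic in $z$.

\begin{thm}\label{thm:1}
Let $T>0$, $0<\alpha<1/3$, and let $(v_0,\theta_0)$ be smooth compatible data. Then \eqref{eq:PE}, \eqref{eq:bc} has infinitely many continuous weak solutions with $\bu\in C^\alpha(\overline Q;\R^3)$.
\end{thm}

\subsection{Solutions with prescribed energy}
Classical solutions conserve the sum of the horizontal kinetic energy and the work done against buoyancy,
\[
\cE(t)=\frac12\int_U|v(t)|^2\,dx+\int_0^t\!\!\int_U\theta w\,dx\,dt'.
\]
We call a solution \emph{dissipative} if $\cE$ is non-increasing on $[0,T]$.

\begin{thm}\label{thm:2}
In the setting of Theorem~\ref{thm:1}, assume that $\partial_zv_0\not\equiv0$. Let $e\in C^\infty([0,T])$ satisfy
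\[
e(0)=\tfrac12\|v_0\|_2^2,\qquad e^{(k)}(0)=0\ \ (k\ge1),\qquad \min_{[0,T]}e>\tfrac12\|\av{v_0}\|_2^2.
\]
Then there are infinitely many continuous weak solutions with $\bu\in C^\alpha(\overline Q;\R^3)$ and $\cE(t)=e(t)$ for every $t\in[0,T]$.
\end{thm}

The shear assumption means exactly that $\|v_0\|_2>\|\av{v_0}\|_2$. We may therefore take $e(t)=e(0)-c\exp(-1/t)$ with small $c\ge0$.

\begin{cor}\label{cor}
For all $T>0$ and $\alpha<1/3$, every smooth compatible datum with $\partial_zv_0\not\equiv0$ generates infinitely many $C^\alpha$ solutions with constant $\cE$, and infinitely many with strictly decreasing $\cE$.
\end{cor}

This applies even to analytic steady states, such as $v_0=(\cos\pi z,0)$ with $\theta_0=0$ and $\Omega=0$. Both restrictions in the corollary are needed.

\begin{prop}\label{prop:sharp}
\textup{(a)} If a continuous weak solution has $\bu\in C^\alpha(\overline Q)$ with $\alpha>1/3$, then $\cE$ is constant.

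\textup{(b)} If $\theta_0=0$ and $v_0$ is smooth, divergence-free and independent of $z$, then all dissipative continuous weak solutions have the same velocity.
\end{prop}

Part (a) is the argument of \cite{CET}, and for $\theta=0$ it is contained in \cite{BMT23}. Part (b) is the classical relative energy argument. For the hydrostatic Euler equations with smooth data we thus obtain a dichotomy: \emph{dissipative solutions are unique if and only if $\partial_zv_0\equiv0$.}

\begin{rem}
We work in a channel and with smooth data, so the existence of bounded solutions for the rougher data and other domains of \cite{CM,BMT26} is not a special case of our theorems. We make no claim about $\alpha=1/3$ or about the local energy inequality.
\end{rem}

\section{Abstract hydrostatic system}\label{sec:abs}
Let $\BS$ be the space of $2\times3$ matrices $R=(R_h\,|\,R_v)$, where $R_h$ is a symmetric $2\times2$ block and $R_v\in\R^2$. Put
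\[
\BI=(\Id\,|\,0),\qquad \zeta(z)=6z(1-z),\qquad
\cN(\bu)=\partial_tv+\diver(v\otimes\bu)+\Omega v^\perp.
\]
Given $\alpha\in(0,1/3)$, we fix an integer $n\geq2$ with
\begin{equation}\label{eq:n}
\alpha<\frac{n-1}{3n+6},\qquad\text{and set } m=2n.
\end{equation}
A \emph{potential} is an antisymmetric $3\times3$ matrix field $B$ with $B,\nabla B\in C(\overline Q)$ and $B=0$ on $[0,T]\times\partial U$. We consider the following objects.
\begin{itemize}
\item[(H1)] A divergence-free field $\bu^0=(v^0,w^0)\in C^\infty(\overline Q)$ with $w^0=0$ on $\partial U$. We set $X=\{\bu^0+\diver B: B\text{ is a potential}\}$.
\item[(H2)] A stress $R^0=(r(t)\zeta(z)\Id\,|\,R^0_v)$. Here $r$ is Lipschitz, $t^{-m}r(t)$ extends to a positive continuous function on $[0,T]$, $R_v^0\in C^s(\overline Q)$ for all $s<1$, and $|R^0_v|\le Ct^{m-1}\zeta$.
\item[(H3)] An operator $\BK\colon X\to C(\overline Q;\BS)$ with $\BK[\bu^0]=0$ and the following property. For all $K>0$ and $s<1$ there is $C$ such that
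\[
\|\BK[\bu]\|_{C^s(\overline Q)}\le C,\qquad
|\BK[\bu']-\BK[\bu]|(t,x)\le C\zeta(z)\|B\|_{L^\infty((0,t)\times U)}^{1/2}
\]
whenever $\bu\in X$, $B$ is a potential, $\bu'=\bu+\diver B$ and $|\bu|,|\bu'|\le K$.
\end{itemize}

\begin{thm}\label{thm:abs}
Under \textup{(H1)--(H3)} there are infinitely many $\bu\in X\cap C^\alpha(\overline Q)$ which equal $\bu^0$ at $t=0$ and on $\partial U$, and satisfy
\begin{gather}
\cN(\bu)=\cN(\bu^0)+\diver(R^0+\BK[\bu])\quad\text{in }\mathcal D'(Q),\label{eq:abs}\\
\int_U|v|^2\,dx=\int_U\Big(|v^0|^2+\tr(R^0+\BK[\bu])_h\Big)dx\quad\text{for all }t\in[0,T].\label{eq:absE}
\end{gather}
\end{thm}

In the rest of this section we construct $\bu^0$, $R^0$ and $\BK$ for the primitive equations, and deduce Theorem~\ref{thm:1}.

\subsection{Subsolutions}
For bounded $\bu$, let $\Theta[\bu]$ be the solution of \eqref{eq:temp} with the conditions on $\theta$ in \eqref{eq:bc}. Lemma~\ref{lem:par}, applied to $\Theta[\bu]-\theta_0$, shows that for $|\bu|\le K$ and $s<1$
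\begin{equation}\label{eq:Theta}
\sup_t\|\Theta[\bu](t)\|_{C^1(\overline U)}+\|\Theta[\bu]\|_{C^s(\overline Q)}\le C(K,s).
\end{equation}
Let $\bu^a=(v^a,w^a)$ and $\theta^a$ be the Taylor polynomials of degree $m$ given by \eqref{eq:formal}. Then $\diver\bu^a=0$, $\diver_h\av{v^a}=0$, and $w^a=\theta^a=0$ on $\partial U$. For a smooth $\pi^a(t,x_h)$ we have
\begin{equation}\label{eq:app}
\cN(\bu^a)+\nabla_h(\pi^a+\Gamma\theta^a)=O(t^m),\qquad
\partial_t\theta^a+\bu^a\cdot\nabla\theta^a-\cL\theta^a=O(t^m).
\end{equation}

Take $\phi\in C^\infty([0,T];[0,1])$ with $\phi=1+O(t^m)$. Let $(\bar v,P)$ solve
\begin{equation}\label{eq:2D}
\partial_t\bar v+\bar v\cdot\nabla_h\bar v+\Omega\bar v^\perp+\nabla_hP=-\phi^2\diver_h\av{\widetilde{v^a}\otimes\widetilde{v^a}},\qquad \diver_h\bar v=0
\end{equation}
on $[0,T]\times\T^2$, with $\bar v(0)=\av{v_0}$. Here we use the classical fact that the planar Euler equations with smooth datum and force have a global smooth solution \cite{Ka,MB}. The Coriolis term causes no difficulty: up to a gradient it involves only the mean of $\bar v$, which solves a linear ODE. Define
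\[
\bu^0=(\bar v+\phi\,\widetilde{v^a},\ \phi\,w^a),\qquad\theta^0=\Theta[\bu^0].
\]
Then (H1) holds and $v^0(0)=v_0$.

\begin{lem}\label{lem:sub}
There are a continuous function $\pi(t,x_h)$ and a field $R_v^0$ as in \textup{(H2)} such that
\begin{equation}\label{eq:sub}
\cN(\bu^0)+\nabla_h(\pi+\Gamma\theta^0)+\partial_zR_v^0=0.
\end{equation}
Moreover, with $C$ independent of $\phi$,
\begin{equation}\label{eq:close}
\|(\bar v-\av{v^a})(t)\|_2+\|(\theta^0-\theta^a)(t)\|_2\le CJ(t),\qquad J(t)=\int_0^t\big(1-\phi(t')+t'^m\big)\,dt'.
\end{equation}
\end{lem}
\begin{proof}
Subtract the vertical average of the first equation in \eqref{eq:app} from \eqref{eq:2D}. The difference $y=\bar v-\av{v^a}$ satisfies, up to a gradient,
\[
\partial_ty+\bar v\cdot\nabla_hy+y\cdot\nabla_h\av{v^a}+\Omega y^\perp=O(1-\phi+t^m).
\]
The energy estimate gives $\|y\|_2\le CJ$, hence $\|\bu^0-\bu^a\|_2\le C(1-\phi+J)$. The function $\vartheta=\theta^0-\theta^a$ has zero initial and boundary values, and
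\[
\partial_t\vartheta+\bu^0\cdot\nabla\vartheta-\cL\vartheta=F,\qquad F=(\bu^a-\bu^0)\cdot\nabla\theta^a+O(t^m),
\]
with $F\in C^\infty(\overline Q)$. A second energy estimate yields \eqref{eq:close}.

From now on constants may depend on $\phi$. The smooth field $\bu^0-\bu^a$ is $O(t^m)$ in $L^2$, so it is $t^m$ times a smooth field. Thus $F=O(t^m)$, and Lemma~\ref{lem:par} gives $\|\vartheta(t)\|_{C^{1+s}}\le Ct^m$. Extend $\vartheta$ and $F$ by zero to $t<0$. Then $\vartheta(t)-\vartheta(t-\tau)$ solves the same equation with a right-hand side of size $O(\tau)$. By Lemma~\ref{lem:par} again, $\nabla\vartheta$ is Lipschitz in time.

Consequently $\mathcal R=\cN(\bu^0)+\nabla_h\Gamma\theta^0$ lies in $C^s(\overline Q)$ for all $s<1$, and comparison with \eqref{eq:app} gives $\widetilde{\mathcal R}=O(t^{m-1})$. By \eqref{eq:2D}, $\av{\mathcal R}=-\nabla_h\pi$ with $\pi=P-\av{\Gamma\theta^0}$. The field $R^0_v=-\int_0^z\widetilde{\mathcal R}\,dz'$ vanishes at $z=0$ and $z=1$, and so has all the required properties.
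\end{proof}

\subsection{Reformulation of the primitive equations}
Let $\cE^0$ denote the functional $\cE$ evaluated on $(\bu^0,\theta^0)$.

\begin{prop}\label{prop:red}
For every $r$ as in \textup{(H2)} there are infinitely many continuous weak solutions with data $(v_0,\theta_0)$ such that $\bu\in C^\alpha(\overline Q)$ and $\cE=\cE^0+r$.
\end{prop}
\begin{proof}
Let $\BH$ be the operator of Lemma~\ref{lem:H}. For $\bu\in X$ and $\theta=\Theta[\bu]$ put
\begin{gather*}
\BK[\bu]=-\BH(\theta-\theta^0)+c[\bu](t)\,\zeta\,\BI,\\
c[\bu](t)=\frac12\int_U\tr\big(\BH(\theta-\theta^0)\big)_h\,dx-\int_0^t\!\!\int_U(\theta w-\theta^0w^0)\,dx\,dt'.
\end{gather*}
We check (H3). Clearly $\BK[\bu^0]=0$, and the $C^s$ bound follows from \eqref{eq:Theta} and Lemma~\ref{lem:H}. Let $\bu'=\bu+\diver B$ and $\theta'=\Theta[\bu']$. Then $\theta'-\theta$ solves the equation of Lemma~\ref{lem:par} with drift $\bu'$ and right-hand side
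\[
-(\bu'-\bu)\cdot\nabla\theta=-\diver(B^T\nabla\theta).
\]
Hence $\|(\theta'-\theta)(t)\|_{C^1}\le C\|B\|_{L^\infty((0,t)\times U)}^{1/2}$. Furthermore, $\int_U\theta(w'-w)\,dx=-\int_U(B\nabla\theta)_3\,dx$ is bounded both by $C$ and by $C\|B(t)\|_\infty$, hence by $C\|B(t)\|_\infty^{1/2}$. Together with Lemma~\ref{lem:H} this proves (H3).

Let $\bu$ be given by Theorem~\ref{thm:abs}. Since $\diver\big((r+c[\bu])\zeta\BI\big)=0$, equations \eqref{eq:abs} and \eqref{eq:sub} give $\cN(\bu)+\nabla_hp=0$ with $p=\pi+\Gamma\theta$. Also $\partial_zp=-\theta$. Finally $\int_U\zeta\,dx=1$, so \eqref{eq:absE} and the choice of $c[\bu]$ give $\cE=\cE^0+r$.
\end{proof}

Theorem~\ref{thm:1} follows by taking $\phi=1$ and $r=t^m$.

\section{Existence result for the abstract system}\label{sec:exist}
We write $D_\bu=\partial_t+\bu\cdot\nabla$. In estimates, $|\nabla^kF|$ is the maximum over all components of $F$ and all spatial derivatives of order $k$. For an integer $\mu$ we set
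\[
d=\mu^{-n},\qquad\lambda=\mu^{3n+4},\qquad\omega=d\lambda,\qquad N=3n+5.
\]
The next lemma is one step of the iteration, in normalised variables. It is proved in Section~\ref{sec:osc}.

\begin{lem}[Oscillatory lemma]\label{lem:osc}
There are an absolute constant $c_0\in(0,1)$ and constants $C_*,\mu_0$ depending only on $n$ with the following property. Let $\mu\ge\mu_0$ and $|\Omega|\le1$. Let $\bu,a,M$ be smooth on $(-\infty,T]\times\R^3$, with values in $\R^3,\R,\BS$ and a common integer period in $x_1,x_2$. Assume that $\bu$ is bounded and divergence-free, that $a=0$ for large $|z|$, and that $|a|\le d$ and $|M-\BI|\le c_0$. Assume also that, for $l\in\{0,1\}$ and $1\le k+l\le N$,
\begin{equation}\label{eq:hyp}
|\nabla^kD_\bu^la|\le d/\lambda,\qquad|\nabla^kD_\bu^lM|\le1,\qquad|\nabla^kD_\bu^l\bu|\le1\ \ (\text{if }k\ge1).
\end{equation}
Then there are smooth fields $B$ (antisymmetric) and $E$ ($\BS$-valued), with the same period, such that $\bW=\diver B$ and $\bu'=\bu+\bW$ satisfy the following.
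\begin{itemize}
\item[(i)] $\cN(\bu')+\diver E=\cN(\bu)+\diver(a^2M)$. At each time, the integral of $|v'|^2-|v|^2+\tr(E-a^2M)_h$ over a horizontal period cell times $\R$ is zero.
\item[(ii)] $|B|+|\nabla B|+|\nabla\bW|+|D_\bu\bW|\le\lambda$. For $l\in\{0,1\}$ and $k+l\le N$,
\[
|\nabla^kD_{\bu'}^lE|\le C_*\frac{\mu^2d}{\lambda}\lambda^k\omega^l,\qquad
|\nabla^kD_{\bu'}^l\bu'|\le C_*d\lambda^k\omega^l\ \ (\text{if }k\ge1).
\]
\item[(iii)] For each $(t,x)\in\supp B\cup\supp E$ there is $(t',x')\in\supp a$ with $|t-t'|\le1$ and $|x-x'|\le C_*(1+\|\bu\|_\infty)$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
\emph{Step 1: parameters.} Fix an integer $\mu\ge\max(\mu_0,C_*,24/c_0)$. Choose a positive $r_*\in C^\infty([0,T])$ with $|t^{-m}r/r_*-1|\le c_0/4$, and let $\rho=t^mr_*\zeta$. Extended by zero, $\rho$ is Lipschitz on $(-\infty,T]\times\R^3$. We extend $\bu^0$ to this set as a smooth divergence-free field, bounded with all its derivatives. To do so, extend $v^0$ with compact support in $(t,z)$ and put $w^0=-\int_0^z\diver_hv^0\,dz'$.

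For a large integer $\Lambda$ and $q\ge0$ define
\begin{gather*}
\delta_q=d^{2q}\max\rho,\qquad b_q=(3\delta_q)^{1/2}/d,\qquad L_q=L_0\mu^q,\\
\Lambda_q=\Lambda\mu^{(3n+6)q},\qquad\ell_q=\Lambda^{-1/2}\mu^{-(2n+2)q},\qquad s=\frac{2n+1}{2n+2}.
\end{gather*}
On $\{\rho\ge\delta_{q+1}\}$ we have $t\ge c\mu^{-q-1}$, while $|R_v^0|\le C\rho/t$. We can therefore fix $L_0\ge1$ so that, for all $q$,
\begin{equation}\label{eq:R0}
|R^0_h-\rho\,\Id|\le\tfrac{c_0}4\rho,\qquad|R^0_v|\le\tfrac{c_0}4L_q\rho\qquad\text{on }\{\rho\ge\delta_{q+1}\}.
\end{equation}
In this proof, constants implied by $\lesssim$ are independent of $q$ and $\Lambda$, and $o(\cdot)$ refers to $\Lambda\to\infty$, uniformly in $q$. The definitions give
\begin{equation}\label{eq:par}
\ell_q^s=o(\delta_{q+1}),\qquad\frac{L_q}{b_q\Lambda_q}=o(\ell_q),\qquad\frac{L_qb_q}{\Lambda_q}\lesssim\ell_q^2,\qquad\sum_q\frac{\ell_q}{\delta_{q+1}}=o(1).
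\end{equation}
We call
\begin{gather*}
\hat t=b_q\Lambda_qt,\qquad\hat x=\Lambda_q(x_h,\,z/L_q),\\
\hat\bu=b_q^{-1}(v,\,w/L_q),\qquad\hat R=b_q^{-2}(R_h\,|\,R_v/L_q)
\end{gather*}
the \emph{$q$-variables}. This change preserves incompressibility. It multiplies $\cN(\bu)$ and $\diver R$ by the same factor, provided $\Omega$ is replaced by $\Omega/(b_q\Lambda_q)=o(1)$. The horizontal period becomes the integer $\Lambda_q$.

\emph{Step 2: cut-offs.} Let $\eta\colon\R\to[0,1]$ be smooth, with $\eta=0$ on $(-\infty,2]$ and $\eta=1$ on $[3,\infty)$. Put
\[
\rho_q=\rho-\eta(\rho/\delta_q)^2(\rho-\delta_q),\qquad a_q=\eta(\rho/\delta_{q+1})(\rho_q-\delta_{q+1})^{1/2}.
\]
Then $\rho_0=\rho$ and $\min(\rho,\delta_q)\le\rho_q\le\min(\rho,3\delta_q)$. Since $\rho_q=\rho$ wherever $\eta(\rho/\delta_{q+1})<1$, we have
\[
a_q^2=\rho_q-\rho_{q+1}\le3\delta_q,\qquad a_q^2\ge\delta_q/2\ \text{ on }\{\rho\ge\delta_q\}.
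\]
Moreover, $\supp a_q\subset\{\rho\ge2\delta_{q+1}\}$, and $\delta_q^{-1/2}a_q$ is a smooth function of $\rho/\delta_q$ which does not depend on $q$ and is constant for large arguments.

\emph{Step 3: the inductive statement.} We construct smooth fields $\bu_q,E_q$, starting from $\bu^0$ and $0$ at $q=0$. Once $\bu_q$ is known, let $G_q$ be the space-time mollification of $R^0+\BK[\bu_q]$ at scale $\ell_q$, with a kernel that uses only past times. By \eqref{eq:par}, it is defined on $\{\rho>\delta_{q+1}/2\}$. Set
\[
P_0=0,\qquad P_{q+1}=(1-\rho_{q+1}/\rho)\,G_q,
\]
where products with cut-offs are extended by zero. We require the following.
\begin{itemize}
\item[(A)] $\cN(\bu_q)=\cN(\bu^0)+\diver(P_q-E_q)$ and $\int_U|v_q|^2=\int_U\big(|v^0|^2+\tr(P_q-E_q)_h\big)$.
\item[(B)] $\supp E_q\subset\{\rho\ge\delta_q\}$. In the $q$-variables, for $l\in\{0,1\}$ and $k+l\le N$,
\[
|\nabla^kD_{\hat\bu_q}^l\hat E_q|\le d^2/\mu,\qquad|\nabla^kD_{\hat\bu_q}^l\hat\bu_q|\le1\ \ (\text{if }k\ge1).
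\]
\item[(C)] For $i<q$ we have $\bu_{i+1}-\bu_i=\diver B_i$, where $B_i$ is a potential supported in $\{\rho\ge\delta_{i+1}\}$ and $\Lambda_i|B_i|+|\nabla B_i|\le\lambda L_ib_i$.
\end{itemize}
For $q=0$ these conditions hold if $\Lambda$ is large. Assume them for some $q$.

\emph{Step 4: the stress to be produced.} Since $\sum L_ib_i<\infty$, condition (C) gives $|\bu_i|\le K$ for $i\le q$, with $K$ independent of $q$ and $\Lambda$. By (H3) and \eqref{eq:par},
\[
|\BK[\bu_{i+1}]-\BK[\bu_i]|\lesssim\ell_i\zeta\qquad(i<q).
\]
Because of the support of $B_i$, this difference vanishes at time $t$ unless $\delta_{i+1}\lesssim t^m$. In that case $\zeta\lesssim\rho/\delta_{i+1}$. Summation gives
\begin{equation}\label{eq:Ksmall}
|\BK[\bu_q]|=o(\rho).
\end{equation}
Together with the $C^s$ bounds in (H2) and (H3), we also obtain
\begin{equation}\label{eq:G}
\begin{aligned}
|G_q-R^0-\BK[\bu_q]|+\sum_{k=1}^N\ell_q^k|\nabla_{t,x}^kG_q|&\lesssim\ell_q^s&&\text{on }\{\rho\ge\delta_{q+1}\},\\
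\sum_{k=0}^N\ell_q^k|\nabla_{t,x}^k(G_q-G_{q-1})|&\lesssim\ell_q^s&&\text{on }\{\rho\ge\delta_q\},\ q\ge1.
\end{aligned}
\end{equation}
Define
\begin{equation}\label{eq:M}
M_q=\BI+\eta\Big(\frac{2\rho}{\delta_{q+1}}\Big)\Big(\frac{G_q}{\rho}-\BI\Big)+\frac{(1-\rho_q/\rho)(G_q-G_{q-1})}{a_q^2}+\frac{E_q}{a_q^2}.
\end{equation}
The last two terms are supported in $\{\rho\ge\delta_q\}$, and are absent for $q=0$. The cut-off in the second term equals $1$ on $\supp a_q$, so
\begin{equation}\label{eq:aM}
a_q^2M_q=P_{q+1}-P_q+E_q.
\end{equation}

We claim that $\hat\bu_q$, $\hat a=a_q/b_q$ and $\hat M=((M_q)_h\,|\,(M_q)_v/L_q)$ satisfy the hypotheses of Lemma~\ref{lem:osc} in the $q$-variables. Call $F$ \emph{slow} if $|\nabla_{t,x}^kF|\lesssim\ell_q^{-k}$ for $0\le k\le N$ in the original variables. By (B), the bound $|\hat\bu_q|\le K/b_q$ and the second relation in \eqref{eq:par}, a slow function satisfies
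\[
|\nabla^kD^l_{\hat\bu_q}F|=o(1)\qquad(l\le1,\ 1\le k+l\le N)
\]
in the $q$-variables.

The function $\hat a$ is slow and $|\hat a|\le d$. By \eqref{eq:R0}--\eqref{eq:G}, the contributions to $\hat M$ of the second and third terms in \eqref{eq:M} are slow, and they are bounded by $c_0/4+o(1)$ and $o(1)$ respectively. On $\{\rho\ge\delta_q\}$ the function $\hat a^{-2}$ is slow and at most $6/d^2$. By (B), the last contribution $\hat E_q/\hat a^2$ and its derivatives in \eqref{eq:hyp} are thus bounded by $6/\mu+o(1)\le c_0/4+o(1)$. This proves the claim for all large $\Lambda$, independently of $q$.

\emph{Step 5: the next iterate.} Apply Lemma~\ref{lem:osc} and return to the original variables. This defines $\bu_{q+1}=\bu_q+\bW_q$ and $E_{q+1}$. Here $\bW_q=\diver B_q$, where $B_q=b_q\Lambda_q^{-1}\mathsf L B\mathsf L$ and $\mathsf L=\operatorname{diag}(1,1,L_q)$.

Condition (A) follows from (i) and \eqref{eq:aM}. By (iii), the supports of $B_q$ and $E_{q+1}$ lie within distance $O(L_q/(b_q\Lambda_q))=o(\delta_{q+1})$ of $\{\rho\ge2\delta_{q+1}\}$, hence in $\{\rho\ge\delta_{q+1}\}$. The first bound in (ii) gives (C), since $B_{33}=0$. Together with $|\bu_q|\le K$ it also gives
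\begin{equation}\label{eq:W}
|\bW_q|+\Lambda_q^{-1}|\nabla_{t,x}\bW_q|\lesssim L_qb_q.
\end{equation}
In passing from the $q$-variables to the $(q+1)$-variables, spatial derivatives are multiplied by at most $(\mu\lambda)^{-1}$ and the material derivative by $(\mu^2\omega)^{-1}$. Velocities are multiplied by at most $d^{-1}$ and stresses by at most $d^{-2}$. The remaining bounds in (ii) therefore become
\[
C_*\frac{\mu^2}{d\lambda}=C_*\frac{d^2}{\mu^2}\le\frac{d^2}\mu\qquad\text{and}\qquad C_*\mu^{-k}\le1.
\]
This is (B), and the induction is complete.

\emph{Step 6: the limit.} By \eqref{eq:W}, $\|\bW_q\|_{C^\alpha}\lesssim\Lambda^\alpha\mu^{(\alpha(3n+6)-(n-1))q}$, which is summable by \eqref{eq:n}. Hence $\bu_q\to\bu=\bu^0+\diver\sum_qB_q\in X$ in $C^\alpha(\overline Q)$, and $\bu=\bu^0$ where $\rho=0$. By (B) and (H3), $E_q\to0$ and $\BK[\bu_q]\to\BK[\bu]$ uniformly. Since $|R^0+\BK[\bu_q]|\lesssim\rho^{1-1/m}$, we have in $Q$
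\[
|P_{q+1}-R^0-\BK[\bu_q]|\lesssim\ell_q^s+\rho_{q+1}\rho^{-1/m}\lesssim\ell_q^s+\delta_{q+1}^{1-1/m}\to0.
\]
Passing to the limit in (A) gives \eqref{eq:abs} and \eqref{eq:absE}.

By \eqref{eq:absE} and \eqref{eq:Ksmall}, $\|v(t)\|_2>\|v^0(t)\|_2$ for $t>0$ and large $\Lambda$, so $\bu\ne\bu^0$. On the other hand $\sum_q|B_q|\lesssim\Lambda^{-1}$, so $\bu\to\bu^0$ in $\mathcal D'(Q)$ as $\Lambda\to\infty$. Infinitely many of these solutions are therefore distinct.
\end{proof}

\section{Proof of Lemma~\ref{lem:osc}}\label{sec:osc}
In this section constants depend only on $n$ and on the number of derivatives taken, and $\mu$ is large in terms of $n$. We put $\sigma=\mu^2$ and note that $\lambda=\mu^{N-1}$ and $\sigma\le\omega\le\lambda$. The subscript $h$ denotes the horizontal part of a vector.

\subsection{Regularisation}
Let $F^*$ be the spatial mollification of $F$ at scale $1/\mu$, with a smooth kernel supported in the unit ball, of integral one, whose moments of orders $1,\dots,N$ vanish. For $k\le k'\le N$, the quantity $|\nabla^k(F-F^*)|$ is bounded by $C\mu^{k-k'}$ times the local supremum of $|\nabla^{k'}F|$. Set $\bV=\bu^*$ and $D=D_{\bV}$. Then
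\[
D\bV=(D_\bu\bu)^*+\diver\mathsf Q,\qquad\mathsf Q=\bV\otimes\bV-(\bu\otimes\bu)^*.
\]
The tensor $\mathsf Q$ does not change if a constant is added to $\bu$. To estimate it at a point, we may thus assume that $\bu$ vanishes there, and so is bounded in $C^N$ on the surrounding unit ball. Comparing both terms of $\mathsf Q$ with $\bu\otimes\bu$ gives $|\nabla^k\mathsf Q|\lesssim\mu^{k-N}$ for $k\le N$. For $k>N$ the same bound holds for each term separately. Using also $D(\bu-\bV)=D_\bu\bu-D\bV-(\bu-\bV)\cdot\nabla\bu$, we find
\begin{gather}
|\nabla^k\bV|\lesssim\mu^{(k-N)_+},\qquad|\nabla^kD\bV|\lesssim\mu^{k-1}\qquad(k\ge1),\label{eq:V}\\
|\nabla^kD^l(\bu-\bV)|\lesssim\mu^{k+l-N}\qquad(l\le1,\ k+l\le N).\label{eq:uV}
\end{gather}
In particular, the bounds on $a$ and $M$ in \eqref{eq:hyp} hold, up to a constant, with $D$ in place of $D_\bu$.

We record estimates by means of two classes. For $\mu\le\Xi\le\lambda$ we write $F\in\cS_\Xi$ if
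\[
|\nabla^kF|+\mu^{-1}|\nabla^kDF|+(\mu\omega)^{-1}|\nabla^kD^2F|\lesssim\Xi^k\qquad\text{for all }k\ge0.
\]
We write $F\in\cF$ if $|\nabla^kD^lF|\lesssim\lambda^k\omega^l$ for $l\le1$ and $k+l\le N$. Both classes are closed under products, and $\cS_\Xi$ is closed under composition with functions that are smooth near a fixed compact set containing the range. From \eqref{eq:V}, \eqref{eq:uV} and $[\partial_i,D]=\partial_i\bV\cdot\nabla$ we get
\begin{equation}\label{eq:rules}
\begin{gathered}
\cS_\Xi\subset\cS_\lambda\subset\cF,\qquad\nabla\cS_\Xi\subset\Xi\,\cS_\Xi,\qquad D\cS_\lambda\subset\mu\cF,\\
\nabla\bV,\ \nabla^2\bV\in\cF,\qquad\bu-\bV\in\lambda^{-1}\cF.
\end{gathered}
\end{equation}

Let $t_j=j/\mu$ for $j\in\mathbb Z$. All time intervals are understood to be intersected with $(-\infty,T]$. On $[t_{j-2},t_{j+2}]$ let $\Psi^j$ solve $D\Psi^j=0$ with $\Psi^j(t_{j-2},x)=x$. The identity $D\nabla\Psi^j=-\nabla\Psi^j\nabla\bV$, together with \eqref{eq:V} and Gronwall's lemma, gives
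\begin{equation}\label{eq:Psi}
|\nabla\Psi^j-\Id|\lesssim\mu^{-1},\qquad|\nabla^k\Psi^j|\lesssim\mu^{(k-N)_+}\ \ (k\ge1),\qquad\nabla\Psi^j\in\cS_\mu.
\end{equation}

Express $a$ and $M$ in the coordinates $(t,\Psi^j)$, in which $D$ becomes $\partial_t$. By \eqref{eq:Psi}, their bounds persist up to a constant. Mollify them in space as above, and in time at scale $1/\omega$ using only past times. Returning to $(t,x)$, we obtain functions $a_j,M_j$ on $[t_{j-1},t_{j+1}]$ with
\begin{equation}\label{eq:aj}
a_j\in d\,\cS_\mu,\qquad\nabla a_j\in d\lambda^{-1}\cS_\mu,\qquad M_j\in\cS_\mu.
\end{equation}
Indeed, the first time derivative is controlled by \eqref{eq:hyp}, the second costs a factor $\omega$, and each further spatial derivative costs at most $\mu$.

Moreover, $|M-M_j|\lesssim\mu^{-N}+\omega^{-1}\lesssim\omega^{-1}$, while $|\nabla^kD^l(M-M_j)|\lesssim1$ for $l\le1$ and $1\le k+l\le N$. Hence $M-M_j\in\omega^{-1}\cF$. In the same way $a-a_j\in d\omega^{-1}\cF$. Since $d^2/\omega=d/\lambda$, it follows that
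\begin{equation}\label{eq:err1}
a^2M-a_j^2M_j\in d\lambda^{-1}\cF.
\end{equation}

\subsection{Coordinates and tubes}
Let $\varsigma=(-1)^j$ and $\bn_j=(\varsigma,\varsigma,1)$. The vectors $\bn_j$, $\bn_{j+1}$, $(1,0,0)$ form a basis, so we can define $\Phi^j$ on $[t_{j-1},t_{j+2}]$ by
\[
\bn_j\cdot\Phi^j=\bn_j\cdot\Psi^j,\qquad\bn_{j+1}\cdot\Phi^j=\bn_{j+1}\cdot\Psi^{j+1},\qquad\Phi^j_1=\Psi^j_1.
\]
Then $D\Phi^j=0$, the map $\Phi^j-x$ is horizontally periodic, and $\Phi^j$ satisfies \eqref{eq:Psi}. The purpose of this choice is the identity
\begin{equation}\label{eq:fol}
\bn_j\cdot\Phi^{j-1}=\bn_j\cdot\Phi^j=\bn_j\cdot\Psi^j\qquad\text{on }[t_{j-1},t_{j+1}].
\end{equation}

For each parity of $j$ we use the five directions
\begin{gather*}
\bk_1=(1,0,-\varsigma),\qquad\bk_2=(1,2,-3\varsigma),\qquad\bk_3=(1,-2,\varsigma),\\
\bk_4=(\varsigma,0,5),\qquad\bk_5=(0,\varsigma,5).
\end{gather*}
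The first three are \emph{tangential}, that is $\bn_j\cdot\bk_i=0$. The last two satisfy $\bn_j\cdot\bk_i=6$.

To each of the twenty labels (parity, sign $\pm$, index $i$) we assign a closed geodesic of $\T^3$ with direction $\bk_i$. We choose these geodesics pairwise disjoint. We also require that, for each parity, the function $y\mapsto\bn_j\cdot y\in\T$ takes six different values on the six tangential geodesics. Each condition excludes only a null set of base points, so the choice is possible.

For $\iota=(j,\pm,i)$ let $\psi_\iota\in C^\infty(\T^3)$ depend only on the label of $\iota$, be supported in a thin tube around the corresponding geodesic, and satisfy
\[
\bk_i\cdot\nabla\psi_\iota=0,\qquad\int_{\T^3}\psi_\iota=0,\qquad\int_{\T^3}\psi_\iota^2=1.
\]
We take the tubes so thin that they are disjoint, and that the tangential tubes of one parity have disjoint images under $y\mapsto\bn_j\cdot y$. Finally, set
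\[
\Phi_{(j,-,i)}=\Phi^{j-1},\qquad\Phi_{(j,+,i)}=\Phi^j,\qquad\xi_\iota=(\nabla\Phi_\iota)^{-1}\bk_i\in\cS_\mu.
\]

\subsection{Diverting the momentum flux}
Choose $\chi\in C_c^\infty((-\frac34,\frac34))$ with $\sum_j\chi(\tau-j)^2=1$. On $\R\times\T$ let $f(\tau,y)=8\tau+\cos2\pi y$. The coordinates will be exchanged near the curve $f=0$. Let $\gamma_\pm$ be smooth functions of $f$ such that $\gamma_+^2+\gamma_-^2=1$ and $\gamma_\pm=0$ where $\pm f\le-\frac14$. Let $\beta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac12,\infty)$. Put
\[
\beta_\pm=\beta(\pm f)\Big(\int_\T\big(\beta(f)^2+\beta(-f)^2\big)\,dy\Big)^{-1/2},\qquad H=\beta_+^2+\beta_-^2.
\]
For every $\tau$, the set $\{y:|f|\ge\frac12\}$ has measure at least $\frac13$. Hence $0\le H\le3$ and $\int_\T H\,dy=1$. Let $H_0=1-H$, and let $H_{i+1}$ be the primitive of $H_i$ in $y$ with zero mean.

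Fix $j$ and work on $[t_{j-1},t_{j+1}]$. We evaluate the functions just defined at
\[
\tau=\mu t-j,\qquad y=\sigma\Psi^j_1,
\]
which turns them into elements of $\cS_\sigma$. We write $\chi_j=\chi(\mu t-j)$. Let
\[
\nu=\frac{\nabla(\bn_j\cdot\Psi^j)}{\partial_z(\bn_j\cdot\Psi^j)}=\bn_j+O(\mu^{-1}),\qquad\mathcal X_l=\partial_l-\nu_l\partial_z\quad(l=1,2).
\]
Then $\nu_3=1$, and by \eqref{eq:fol} we have $\xi_{(j,\pm,i)}\cdot\nu=0$ for $i\le3$ and both signs.

For a symmetric $2\times2$ field $S$, put $Z[S]=(\partial_zS\,|-\diver_hS)$ and $(\mathcal X\cdot S)_i=\sum_l\mathcal X_lS_{il}$. Then
\begin{equation}\label{eq:Z}
\diver Z[S]=0,\qquad Z[S]\nu=-\mathcal X\cdot S.
\end{equation}
Let $b=(\mathcal X_1\Psi_1^j,\mathcal X_2\Psi_1^j)=(1,0)+O(\mu^{-1})$. For $F\in\R^2$, the symmetric matrix
\[
\Sigma(F)=\frac{F\otimes b+b\otimes F}{b\cdot b}-\frac{(F\cdot b)\,b\otimes b}{(b\cdot b)^2}
\]
satisfies $\Sigma(F)b=F$. Define
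\[
F_0=M_j\nu,\qquad F_{i+1}=-\sigma^{-1}\mathcal X\cdot\Sigma(F_i),\qquad S_j=\sigma^{-1}\sum_{i=0}^{N-1}H_{i+1}\Sigma(F_i).
\]
By \eqref{eq:rules}, $F_i\in\mu^{-i}\cS_\mu$ and $S_j\in\sigma^{-1}\cS_\sigma$. Since $|\partial_z\Psi_1^j|\lesssim\mu^{-1}$ and $\mu/\sigma=\mu^{-1}$, we also have $|\partial_zS_j|\lesssim\mu^{-1}$. The sum $\mathcal X\cdot S_j=\sum_i(H_iF_i-H_{i+1}F_{i+1})$ telescopes to $(1-H)F_0-H_NF_N$. Therefore, by \eqref{eq:Z},
\begin{equation}\label{eq:Mprime}
M_j':=M_j+Z[S_j]-(0\,|\,H_NF_N)\qquad\text{satisfies}\qquad M_j'\nu=HF_0.
\end{equation}
Thus $M_j'$ carries no flux across the leaves where $|f|\le\frac13$.

We now decompose $M'_j$. Write $\xi_i^\pm=\xi_{(j,\pm,i)}$. For each sign, first define $c_4^\pm,c_5^\pm$, and then $c_1^\pm,c_2^\pm,c_3^\pm$, by the linear systems
\begin{align*}
\sum_{i=4}^5c_i^\pm(\xi_i^\pm\cdot\nu)\,\xi^\pm_{i,h}&=F_0,\\
\sum_{i=1}^3c_i^\pm\,\xi^\pm_{i,h}\otimes\xi^\pm_{i,h}&=(M_j')_h-\sum_{\epsilon\in\{+,-\}}\beta_\epsilon^2\sum_{i=4}^5c_i^\epsilon\,\xi^\epsilon_{i,h}\otimes\xi^\epsilon_{i,h}.
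\end{align*}
In the model case $\xi_i^\pm=\bk_i$, $\nu=\bn_j$, $M_j=\BI$, $\partial_zS_j=0$, both systems are invertible, with solutions
\[
c_4=c_5=\tfrac16,\qquad(c_1,c_2,c_3)=\big(1-\tfrac H6\big)\big(\tfrac34,\tfrac18,\tfrac18\big).
\]
All these numbers are at least $\frac1{16}$. The actual data differ from the model by at most $c_0+C/\mu$. If $c_0$ is a small absolute constant and $\mu$ is large, we thus have $c_i^\pm\ge\frac1{32}$ and $c_i^\pm\in\cS_\sigma$. Set
\[
A_{(j,\pm,i)}=\chi_ja_j\gamma_\pm\sqrt{c_i^\pm}\quad(i\le3),\qquad A_{(j,\pm,i)}=\chi_ja_j\beta_\pm\sqrt{c_i^\pm}\quad(i=4,5).
\]
Then $A_\iota\in d\,\cS_\sigma$, and for fixed $j$
\begin{equation}\label{eq:dec}
\sum_{\pm,\,i}A_\iota^2\,\xi_{\iota,h}\otimes\xi_\iota=\chi_j^2a_j^2M_j'.
\end{equation}
Indeed, the horizontal blocks agree by the second system. By the first system and \eqref{eq:Mprime}, both sides map $\nu$ to $\chi_j^2a_j^2HF_0$. As $\nu_3=1$, the last columns agree too.

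Let $Z_1=\sum_jZ[\chi_j^2a_j^2S_j]$, which is divergence-free. By \eqref{eq:aj}, it differs from $\sum_j\chi_j^2a_j^2Z[S_j]$ by an element of $d^2\lambda^{-1}\cF$. Combining this with \eqref{eq:err1}, \eqref{eq:Mprime}, \eqref{eq:dec} and $F_N\in\lambda^{-1}\cS_\mu$, we obtain
\begin{equation}\label{eq:err2}
a^2M+Z_1-\sum_\iota A_\iota^2\,\xi_{\iota,h}\otimes\xi_\iota\in d\lambda^{-1}\cF.
\end{equation}

\begin{lem}\label{lem:disj}
At each point, at most one of the functions $A_\iota\psi_\iota(\lambda\Phi_\iota)$ is non-zero.
\end{lem}
\begin{proof}
The indices that use a given map $\Phi^j$ are $(j,+,i)$ and $(j+1,-,i)$. They have different labels, hence disjoint tubes.

Suppose that $\chi_j\chi_{j+1}\ne0$. Then $\mu t-j>\frac14$ and $\mu t-j-1<-\frac14$, so $f>1$ for the index $j$ and $f<-1$ for the index $j+1$. Only the amplitudes with indices $(j,+,i)$ and $(j+1,-,i)$ can be non-zero, and all of them use $\Phi^j$.

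It remains to consider $(j,-,i)$ and $(j,+,i')$. If both amplitudes are non-zero, the supports of $\gamma_\pm$ and $\beta_\pm$ force $i,i'\le3$. By \eqref{eq:fol}, the points $\lambda\Phi^{j-1}$ and $\lambda\Phi^j$ have the same image under $y\mapsto\bn_j\cdot y$. They therefore cannot lie in two different tangential tubes of this parity.
\end{proof}

\subsection{The perturbation and the new stress}
From now on $i,j,l,p$ are coordinate indices, and repeated indices are summed. In each term of a sum over $\iota$ we drop the subscript $\iota$, and write
\[
\mathsf G=(\nabla\Phi)^{-1}(\nabla\Phi)^{-T},\qquad g=\Delta^{-1}\psi,\qquad g'=\Delta^{-1}(\psi^2-1).
\]
The functions $g,g'\in C^\infty(\T^3)$ are constant in the direction $\bk$. Define
\begin{align*}
\mathsf C_{ijl}&=\lambda^{-2}\sum_\iota A\,(\xi_i\mathsf G_{jl}-\xi_j\mathsf G_{il})\,g(\lambda\Phi),\qquad B_{ij}=\partial_l\mathsf C_{ijl},\qquad\bW=\diver B,\\
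\mathsf Z_{ij}&=\lambda^{-2}\partial_l\partial_p\sum_\iota A^2\big(\xi_i\xi_j\mathsf G_{lp}+\xi_l\xi_p\mathsf G_{ij}-\xi_i\xi_p\mathsf G_{lj}-\xi_l\xi_j\mathsf G_{ip}\big)g'(\lambda\Phi).
\end{align*}
These fields are periodic because $\lambda$ and $\sigma$ are integers, and $B$ is antisymmetric. The bracket in $\mathsf Z$ is antisymmetric in $(j,p)$ and invariant under $(i,l)\leftrightarrow(j,p)$. Hence $\mathsf Z$ is symmetric and divergence-free. Let $Z_2$ consist of its first two rows. By \eqref{eq:rules},
\begin{equation}\label{eq:CBW}
\mathsf C\in d\lambda^{-2}\cS_\lambda,\qquad B\in d\lambda^{-1}\cS_\lambda,\qquad\bW\in d\,\cS_\lambda.
\end{equation}

The leading terms of $\bW$ and $\mathsf Z$ are those containing second derivatives of $g$ or $g'$. All other terms gain a factor $\sigma/\lambda$. Since $\nabla\Phi\,\mathsf G\,\nabla\Phi^T=\Id$ and $\nabla\Phi\,\xi=\bk$, this gives
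\[
\bW-\sum_\iota A\,\xi\,\psi(\lambda\Phi)\in\frac{d\sigma}\lambda\cS_\lambda,\qquad
\mathsf Z-\sum_\iota A^2\xi\otimes\xi\,\big(\psi^2(\lambda\Phi)-1\big)\in\frac{d^2\sigma}\lambda\cS_\lambda.
\]
By Lemma~\ref{lem:disj} there are no cross terms in the square of the first sum. Therefore
\begin{equation}\label{eq:err3}
\sum_\iota A^2\xi_h\otimes\xi+Z_2-\bW_h\otimes\bW\in d^2\sigma\lambda^{-1}\cF.
\end{equation}

We turn to the linear terms. Since $\diver\bV=0$ and $B$ is antisymmetric,
\begin{gather*}
DW_i+\bW\cdot\nabla V_i=\partial_j\big(DB_{ij}-B_{il}\partial_lV_j-B_{jl}\partial_lV_i\big),\\
DB_{ij}=\partial_l\big(D\mathsf C_{ijl}-\mathsf C_{ijp}\partial_pV_l\big).
\end{gather*}
Let $\mathsf J$ be the matrix with $\mathsf J\bW=(\bW_h^\perp,0)$. Let $\mathsf T_{ijl}$ be the symmetrisation in $(j,l)$ of $D\mathsf C_{ijl}-\mathsf C_{ijp}\partial_pV_l+\Omega\mathsf J_{ip}\mathsf C_{pjl}$. Let $Y$ consist of the first two rows of the symmetric matrix
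\[
\partial_l(\mathsf T_{ijl}+\mathsf T_{jil}-\mathsf T_{lij})-B_{il}\partial_lV_j-B_{jl}\partial_lV_i.
\]
As $\partial_j\partial_l(\mathsf T_{jil}-\mathsf T_{lij})=0$, we obtain
\begin{equation}\label{eq:Y}
\diver Y=D\bW_h+\bW\cdot\nabla\bV_h+\Omega\bW_h^\perp,\qquad\int\tr Y_h\,dx=2\int\bW_h\cdot\bV_h\,dx,
\end{equation}
the second identity by integration by parts. By \eqref{eq:rules} and \eqref{eq:CBW}, $Y\in\mu d\lambda^{-1}\cF$.

Finally, define the $\BS$-valued field
\[
E=a^2M+Z_1+Z_2-\bW_h\otimes\bW-Y-\bW_h\otimes(\bu-\bV)-(v-\bV_h)\otimes\bW.
\]
The fields $Z_1$ and $Z_2$ are divergence-free. They are also spatial derivatives of periodic fields with bounded support in $z$, so they have zero integral. Both assertions of (i) now follow from \eqref{eq:Y}.

By \eqref{eq:err2}, \eqref{eq:err3}, \eqref{eq:rules} and the bound on $Y$, we have $E\in\mu^2d\lambda^{-1}\cF$. Next, $D_{\bu'}=D+(\bu-\bV+\bW)\cdot\nabla$, where $\bu-\bV+\bW\in d\cF$ and $d\lambda=\omega$. The bounds defining $\cF$ therefore remain valid with $D_{\bu'}$ in place of $D$. This proves the estimate on $E$ in (ii). The estimate on $\bu'$ follows from \eqref{eq:hyp}, \eqref{eq:CBW} and
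\[
D_{\bu'}\bu'=D_\bu\bu+\bW\cdot\nabla\bu+D_{\bu'}\bW.
\]
By \eqref{eq:CBW}, the first quantity in (ii) is at most $Cd\lambda\le\lambda$.

The fields $B$ and $E$ are supported in $\supp a\cup\bigcup_j\supp a_j$. The value of $a_j$ at a point involves only values of $a$ within distance $C/\mu$ of the backward trajectory of $\bV$ over a time $1/\omega$. This gives (iii) and completes the proof of Lemma~\ref{lem:osc}.\qed

\section{Dissipative solutions}\label{sec:diss}
In view of Proposition~\ref{prop:red}, it remains to choose $\phi$ so that $r=e-\cE^0$ satisfies (H2). We do this by removing the shear within a short time.

\subsection{Prescribing the energy}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
Fix a smooth non-increasing function $\phi_1$ on $[0,\infty)$ with $\phi_1(\tau)=1-\tau^m$ for $\tau\le\frac12$ and $\phi_1(\tau)=0$ for $\tau\ge1$. For $0<\varepsilon<\min(1,T)$, take $\phi(t)=\phi_1(t/\varepsilon)$. The constants below do not depend on $\varepsilon$.

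Let $\cE^a$ be the energy of $(\bu^a,\theta^a)$. Multiplying the first equation in \eqref{eq:app} by $v^a$ gives $\cE^a(t)=e(0)+O(t^{m+1})$. Since $e$ is flat at zero, $e-\cE^a=O(J)$. Moreover,
\begin{align*}
\cE^a-\cE^0={}&\tfrac12(1-\phi^2)\|\widetilde{v^a}\|_2^2+\tfrac12\big(\|\av{v^a}\|_2^2-\|\bar v\|_2^2\big)\\
&+\int_0^t\!\!\int_U\big((1-\phi)\theta^a+\phi(\theta^a-\theta^0)\big)w^a\,dx\,dt',
\end{align*}
and the last two terms are $O(J)$ by \eqref{eq:close}. On $[0,\varepsilon]$ the function $1-\phi$ is non-decreasing and at least $(t/2)^m$, so $J\le Ct(1-\phi)$. Hence
\begin{equation}\label{eq:r}
r(t)=e(t)-\cE^0(t)=(1-\phi(t))\Big(\tfrac12(1+\phi(t))\|\widetilde{v_0}\|_2^2+O(t)\Big),\qquad0\le t\le\varepsilon.
\end{equation}
By assumption $\widetilde{v_0}\ne0$. For small $\varepsilon$ we conclude that $r>0$ on $(0,\varepsilon]$, and that $t^{-m}r(t)\to\varepsilon^{-m}\|\widetilde{v_0}\|_2^2>0$ as $t\to0$.

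For $t\ge\varepsilon$ we have $\bu^0=(\bar v,0)$, and the force in \eqref{eq:2D} vanishes. Thus $\cE^0$ is constant on $[\varepsilon,T]$. By \eqref{eq:r}, its value is
\[
e(0)-\tfrac12\|\widetilde{v_0}\|_2^2+O(\varepsilon)=\tfrac12\|\av{v_0}\|_2^2+O(\varepsilon),
\]
which is less than $\min e$ for small $\varepsilon$. Hence $r>0$ on $(0,T]$. As $r$ is Lipschitz, it satisfies (H2), and Proposition~\ref{prop:red} gives infinitely many solutions with $\cE=e$.
\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
(a) Extend $v,p$ evenly and $w,\theta$ oddly in $z$. By the observation after Definition~\ref{dfn:weak}, equations \eqref{eq:mom} and \eqref{eq:hyd} hold on $\T^2\times\R/2\mathbb Z$. Mollifying in space at scale $\epsilon$ and multiplying by $v_\epsilon$ gives
\[
\frac{d}{dt}\,\frac12\int|v_\epsilon|^2\,dx+\int\theta_\epsilon w_\epsilon\,dx=\int\big((v\otimes\bu)_\epsilon-v_\epsilon\otimes\bu_\epsilon\big):\nabla v_\epsilon\,dx.
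\]
The two factors on the right are $O(\epsilon^{2\alpha})$ and $O(\epsilon^{\alpha-1})$, so the right-hand side tends to zero.

(b) Here $\theta=0$ by uniqueness for \eqref{eq:temp}. Let $\bar v$ be the smooth solution of \eqref{eq:2D} with zero force and datum $v_0$. Test \eqref{eq:mom} with $\bar v$, and use $\diver_h\av v=0$ and $\|v(t)\|_2\le\|v_0\|_2=\|\bar v(t)\|_2$. This yields
\[
\tfrac12\|(v-\bar v)(t)\|_2^2\le-\int_0^t\!\!\int_U(v-\bar v)\otimes(v-\bar v):\nabla_h\bar v\,dx\,dt'.
\]
By Gronwall's lemma $v=\bar v$, and then $w=0$.
\end{proof}

\section{Appendix}\label{sec:app}
\subsection{The hydrostatic pressure as a stress}
\begin{lem}\label{lem:H}
There is a linear operator $\BH$, bounded from $C^k(\overline U)$ to $C^k(\overline U;\BS)$ for $k=0,1$, such that for all $\theta\in C^1(\overline U)$
\[
\diver\BH\theta=\nabla_h\Gamma\theta,\qquad|\BH\theta|\le C\zeta\,\|\theta\|_{C^1}.
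\]
\end{lem}
\begin{proof}
For a kernel $\varrho\in C_c^\infty(\R^2)$, write $[\varrho](x)=\int(\Gamma\theta)(x_h+(1-z)y,1)\,\varrho(y)\,dy$. Fix $\varrho$ with integral one, and set
\[
S=z^2(z-1)[\varrho],\qquad\BH\theta=\big((\Gamma\theta-\partial_zS)\Id\,\big|\,\nabla_hS\big).
\]
Then $\diver\BH\theta=\nabla_h\Gamma\theta$. Integration by parts in $y$ gives
\[
\nabla_hS=z^2[\nabla\varrho],\qquad\partial_zS=(3z^2-2z)[\varrho]-z^2[\diver(y\varrho)].
\]
These formulas show that $\BH$ is bounded on $C^0$ and on $C^1$. They also show that $\BH\theta=0$ at $z=0$ and $z=1$, which implies the pointwise bound.
\end{proof}

\subsection{Parabolic regularity}
\begin{lem}\label{lem:par}
Let $|\bu|\le K$ and $F\in L^\infty(Q)$. The equation $\partial_t\vartheta+\bu\cdot\nabla\vartheta-\cL\vartheta=F$, with zero initial and boundary values, has a unique solution with the Sobolev regularity of Definition~\ref{dfn:weak}. With $Q_t=(0,t)\times U$, $s<1$ and $C=C(K,s,T,\kappa_1,\kappa_2)$,
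\[
\|\vartheta(t)\|_{C^{1+s}(\overline U)}\le C\|F\|_{L^\infty(Q_t)},\qquad\|\vartheta\|_{C^s(\overline Q)}\le C\|F\|_{L^\infty(Q)}.
\]
If moreover $F=\diver Y$, where $Y$ is continuous and vanishes on $\partial U$, then
\[
\|\vartheta(t)\|_{C^1(\overline U)}\le C\|F\|_{L^\infty(Q_t)}^{1/2}\|Y\|_{L^\infty(Q_t)}^{1/2}.
\]
\end{lem}
\begin{proof}
Existence and uniqueness are the standard $L^q$ theory \cite[Chapter IV, \S9]{LSU}. For large $q$ it also gives $\nabla\vartheta\in C(\overline Q)$. We have
\[
\vartheta(t)=\int_0^te^{(t-t')\cL}(F-\bu\cdot\nabla\vartheta)(t')\,dt'.
\]
After odd reflection in $z$, the Dirichlet semigroup is a convolution with a Gaussian. For $0<t\le T$, $\tau>0$ and $0\le s<1$ this gives
\begin{gather*}
\|e^{t\cL}F\|_{C^{1+s}}\le Ct^{-\frac{1+s}2}\|F\|_\infty,\qquad\|e^{t\cL}\diver Y\|_{C^1}\le Ct^{-1}\|Y\|_\infty,\\
\|e^{(t+\tau)\cL}F-e^{t\cL}F\|_\infty\le C\tau^st^{-s}\|F\|_\infty.
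\end{gather*}
The first bound with $s=0$ and the singular Gronwall lemma yield $\|\vartheta(t)\|_{C^1}\le C\|F\|_{L^\infty(Q_t)}$. Inserting this into the integral formula proves the first two estimates. If $F=\diver Y$, the geometric mean of the first two bounds gives $\|e^{t\cL}F\|_{C^1}\le Ct^{-3/4}\|F\|_\infty^{1/2}\|Y\|_\infty^{1/2}$. This is integrable in $t$, and the same Gronwall argument proves the last estimate.
\end{proof}

\end{document}
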